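# The Sakellaridis–Venkatesh conjecture for real reductive symmetric spaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathbf G$ be a connected reductive group over $\mathbb R$ and $\sigma$ an involution of $\mathbf G$ over $\mathbb R$. Let $\mathbf H$ be an $\mathbb R$-subgroup with $(\mathbf G^\sigma)^0\subset\mathbf H\subset\mathbf G^\sigma$, and put $X=\mathbf G/\mathbf H$. Italic letters denote real points, and a subscript $e$ denotes the identity component of a Lie group. Write $\Gamma=\mathrm{Gal}(\mathbb C/\mathbb R)=\{1,\gamma\}$, ${}^LG=\hat G\rtimes\Gamma$ and $W_{\mathbb R}=\mathbb C^\times\sqcup\mathbb C^\times j$.

Sakellaridis and Venkatesh [SV, §16.2] conjecture that $L^2(G/H)$ is built from Arthur packets whose parameters factor through a map ${}^LG_X\times SL_2\to{}^LG$, and that its discrete part comes from discrete parameters.

### Previous results

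The best result I know for real symmetric spaces is that of Moeglin and Renard [MR]. They treat the discrete spectrum, case by case, for thirteen families with $G=GL(n,\mathbb R)$, $U(p,q)$, $Sp(2n,\mathbb R)$ or $SO(p,q)$. They also conjecture a version twisted by a character of $H/H_e$. The whole spectrum is known in particular cases, such as the group case (Harish-Chandra, Langlands), spaces accessible by theta correspondence [GG], and $GL_n(\mathbb C)/GL_n(\mathbb R)$ [BP].

The dual group $\hat G_X$ was constructed by Knop and Schalke [KS]. Galois actions on it are studied in [KS, §10], [BZSV, §4.8] and [Le].

### New results

In §3 we fix a group ${}^LG_X=\hat G_X\rtimes\Gamma$ and commuting maps $\iota:{}^LG_X\to{}^LG$ and $\eta:SL_2(\mathbb C)\to\hat G$. For a bounded parameter $\phi:W_{\mathbb R}\to{}^LG_X$ put
$$\psi_\phi(w,g)=\iota(\phi(w))\,\eta(g).$$
Let $\Pi(\psi)$ be the Arthur packet of $G$ defined by Adams, Barbasch and Vogan [ABV].

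**Theorem A.** For every $(\mathbf G,\sigma,\mathbf H)$ the following hold.

1. Every irreducible subrepresentation of $L^2(G/H)$ lies in $\Pi(\psi_\phi)$ for some $\phi$ with finite centralizer in $\hat G_X$.
2. $L^2(G/H)$ is a countable sum of direct integrals $\int^\oplus\pi_\nu\,d\nu$, with $d\nu$ a Lebesgue measure. In each of them, for almost all $\nu$, every constituent of $\pi_\nu$ lies in $\Pi(\psi_{\phi_\nu})$. Here $\phi_\nu=|\cdot|^\nu\phi$ runs through unitary unramified twists of a discrete parameter of a Levi subgroup of ${}^LG_X$.

**Theorem B.** Let $\chi$ be a character of $H/H_e$. Both assertions hold for $L^2(G/H,\chi)=\mathrm{Ind}_H^G\chi$, with ${}^LG_X$ replaced by the explicit subgroup ${}^LG_{X,\chi}\subset{}^LG$ of §3.3. Its identity component is $\iota(\hat G_X)$.

**Theorem C (converse).** Suppose $\mathbf G$ is semisimple, $G/H$ has discrete series, and the normalized spherical roots lie in the weight lattice of $X$. Then every discrete parameter of ${}^LG_X$ that is far enough from the walls occurs in Theorem A(1).

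These results go beyond [MR] in four ways.

* They cover all reductive groups, including exceptional, quaternionic and spin groups, and Galois pairs.
* They cover the whole Plancherel spectrum.
* They prove the twisted conjecture of [MR].
* Theorem A lifts the parameters to $\hat G_X$ itself, which can be a proper cover of its image in $\hat G$.

The group ${}^LG_X$ is the same for all $G$-orbits on $X(\mathbb R)$, so Theorem A also holds for $L^2(X(\mathbb R))$. Theorem B covers every open subgroup of $\mathbf G^\sigma(\mathbb R)$, because $L^2(G/H_e)=\bigoplus_\chi L^2(G/\mathbf H^0(\mathbb R),\chi)$. I do not address the finer conjectures of [SV] on multiplicities.

The main point is that two signs cancel. Discrete series of $G/H$ are modules $A_{\mathfrak q}(\pi_L)$ in which $\pi_L$ differs from an $(L\cap H)$-invariant character by $\det(\mathfrak u\cap\mathfrak p)$. On the dual side, the Adams–Johnson parameter involves a Tits element, which differs from an element of $\iota(\hat G_X)$ by an element of order at most two. We compute this element (§4) and show that it is dual to that determinant (§5).

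## 2. Results used

Fix a Cartan involution $\theta$ of $\mathbf G$ commuting with $\sigma$, and put $K=G^\theta$. The complexified Lie algebra decomposes as $\mathfrak g=\mathfrak k\oplus\mathfrak p=\mathfrak h\oplus\mathfrak s$. Real Lie algebras carry a subscript $0$.

### 2.1. Characters

See [Bo, §§9–10] and [BT, §14]. Let $\mathbf L$ be connected reductive over $\mathbb R$. A cocycle $a:W_{\mathbb R}\to Z(\hat L)=\mathrm{Hom}(\pi_1(\mathbf L),\mathbb C^\times)$ defines a character $\chi_a$ of $L$, functorially in $\mathbf L$. If $a(z)=z^\lambda\bar z^{\lambda'}$, then $d\chi_a=\lambda$. The character is unitary exactly when $a$ is bounded.

For tori this gives a bijection between $H^1$ and characters. In general every character arises: take a $z$-extension, and use that a simply connected semisimple group has connected real points.

If $\mathbf T$ is a maximally split maximal torus of $\mathbf L$, then $\pi_0(L)$ is generated by the elements $x(-1)$, where $x$ is a real cocharacter of $\mathbf T$. Hence $L=T\,[L_e,L_e]$. So a character of $L$ is determined on $T$, and a character of an open subgroup of $L$ induces to a sum of characters extending it.

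### 2.2. Tits lifts

Fix a $\Gamma$-stable pinning $(\hat T,\hat B,\{e_\alpha\})$ of $\hat G$, with opposite root vectors $f_\alpha$. The character lattice $\Lambda$ of the abstract Cartan of $\mathbf G$ is $X_*(\hat T)$. For $x\in\Lambda$ write $[x]=x(-1)\in\hat T$.

Let $n(w)$ be the Tits lift of $w\in W$, so $n(s_\alpha)=\exp(e_\alpha)\exp(-f_\alpha)\exp(e_\alpha)$. Put $N(w)=\{\alpha>0:w^{-1}\alpha<0\}$. We use these standard properties [Sp, §9.3]:

* $n(ww')=n(w)n(w')$ when lengths add;
* $n(w)n(w^{-1})=\big[\sum_{\alpha\in N(w)}\alpha\big]$;
* $\mathrm{Ad}\,n(w)\,e_\alpha=e_{w\alpha}$ when $\alpha$ and $w\alpha$ are both simple.

### 2.3. Packets

Let $\mathfrak q=\mathfrak l\oplus\mathfrak u$ be a $\theta$-stable parabolic subalgebra, and $\rho_u$ the half-sum of the roots of $\mathfrak u$. For a unitary character $\pi_L$ of $L$, let $A_{\mathfrak q}(\pi_L)$ be the module cohomologically induced in degree $\dim(\mathfrak u\cap\mathfrak k)$, normalized as in [KV]. Call $\pi_L$ *fair* if $(d\pi_L+\rho_u,\alpha)>0$ for all roots $\alpha$ of $\mathfrak u$.

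Regard $\mathfrak q$ as standard, and let $w_0,w_L$ be the longest elements of $W,W_L$. The Adams–Johnson embedding of the $L$-group of $\mathbf L$ ([AJ], [Ta, §4.2.2], [Ar, §7.3]) is given on $W_{\mathbb R}$ by
$$\xi(z)=(z/\bar z)^{\rho_u},\qquad \xi(j)=n(w_Lw_0)\gamma .$$
Here $(z/\bar z)^\lambda$ means $(2\lambda)(z/|z|)$. Let $\eta$ be the principal $SL_2$ of $\hat L$ given by the pinning.

**(P)** *Let $P=MN$ be a real parabolic subgroup of $G$, and take $\mathfrak q,\xi,\eta$ as above for $\mathbf M$. Let $a$ be a bounded cocycle in $Z(\hat L)$ with $\chi_a$ fair. Put $\psi(w,g)=a(w)\xi(w)\eta(g)$, and assume that the centralizer of $\psi(\mathbb R_{>0})$ in $\hat G$ is $\hat M$. Then every constituent of $\mathrm{Ind}_P^GA_{\mathfrak q}(\chi_a)$ lies in $\Pi(\psi)$.*

Indeed, these data form the Jordan decomposition of $\psi$ in the sense of [AIMV], after the shift by $\rho_u$. The unipotent packet on $L$ consists of $\chi_a$ [ABV, Theorem 27.18]. Adams, Ionov, Mason-Brown and Vogan [AIMV] prove that every packet is contained in the set of constituents induced from its unipotent packet. Yang [Ya] proves the reverse inclusion, which gives (P).

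This is our only use of these two recent preprints. If packets are instead defined by this induction, our proofs do not need them.

### 2.4. Discrete series for connected semisimple groups

Put $G'=\mathbf G_{\rm der}(\mathbb R)_e$, $H'=(G'\cap H)_e$ and $K'=K\cap G'$. Let $\mathcal D$ be the space of $K'$-finite, $Z(\mathfrak g')$-finite functions in $L^2(G'/H')$. The following is due to Flensted-Jensen, Oshima–Matsuki, Schlichtkrull and Vogan [FJ, OM, Sch, Vo]; see also [Ba] and [MR, §2].

If $\mathcal D\ne0$, then $\mathfrak s_0\cap\mathfrak g'$ has a Cartan subspace $\mathfrak a'_0\subset\mathfrak k_0$, and $\mathcal D=\bigoplus V_\lambda$. The sum is over regular $\lambda\in i\mathfrak a_0'^*$ modulo the Weyl group of $(\mathfrak k,\mathfrak a')$. The invariant differential operators act on $V_\lambda$ by the character attached to $\lambda$. Let $\mathfrak q=\mathfrak l\oplus\mathfrak u$ be the parabolic subalgebra defined by $\lambda$, and $d$ the trace of $\mathfrak a'$ on $\mathfrak u\cap\mathfrak p$.

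**(D1)** If $V_\lambda\neq0$, it is irreducible. It is isomorphic to the module $A_{\mathfrak q}$ of $G'$ for the character with differential $\lambda-\rho_u$, extended by zero on $\mathfrak l\cap\mathfrak h$.

**(D2)** Let $G^d$ be the dual real form, and $P^d=M^dA^dN^d$ its minimal parabolic subgroup with complexified Lie algebra $\bar{\mathfrak q}\cap\mathfrak g'$. Flensted-Jensen duality and the Poisson transform identify $V_\lambda$ with a space of hyperfunctions on $G^d$. This space consists of the $K'_{\mathbb C}$-finite $f$ with $f(gman)=a^{\rho_u-\lambda}f(g)$ that are supported on the closed $(K'_{\mathbb C}\cap G^d)_e$-orbit of the base point of $G^d/P^d$.

**(D3)** For $\lambda$ far from the walls, $V_\lambda\ne0$ exactly when $\lambda-\rho_u+d$ is the highest weight of a $(K'\cap H')$-spherical representation of $K'$. This is then the lowest $K'$-type, and evaluation at the origin is nonzero on it.

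### 2.5. The Plancherel theorem

**(Pl)** [De, BS] *Let $G$ be in Harish-Chandra's class and $H$ open in $G^\sigma$. Then $L^2(G/H)$ is a countable sum of representations $\int^\oplus\mathrm{Ind}_P^G(\tau\otimes e^\nu)\,d\nu$. Here $P={}^0\!MA_MN$ is a $\sigma\theta$-stable parabolic subgroup, and $\tau$ is a discrete series representation of ${}^0\!M/({}^0\!M\cap H)$. The measure $d\nu$ is Lebesgue measure on a subset of $i(\mathfrak a_{M,0}\cap\mathfrak s)^*$.*

The usual statement also involves conjugates $vHv^{-1}$, which we have absorbed by conjugating $P$. The group $M={}^0\!MA_M$ is the centralizer of $\mathfrak a_M\cap\mathfrak s$.

The same statement holds for $L^2(G/H,\chi)$, with $\tau\subset L^2({}^0\!M/{}^0\!M\cap H,\chi)$. To see this, apply (Pl) to $G\times\chi(H)$ and the graph of $\chi^{-1}$, and take an isotypic part for the finite central factor.

## 3. The $L$-group of $X$

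Sections 3.1 and 3.2 give the construction of [SV, KS] for symmetric spaces. We include the details because the signs matter.

### 3.1. Root data

Let $\mathbf A$ be a maximal torus among those on which $\sigma$ acts by inversion, and let $\mathbf L$ be its centralizer. Then $\mathbf L_{\rm der}\subset\mathbf H^0$. Call a Borel pair $(\mathbf T,\mathbf B)$ over $\mathbb C$ *adapted* if $\mathbf T$ contains such an $\mathbf A$, and each positive root satisfies $\sigma\alpha=\alpha$ or $\sigma\alpha<0$.

Adapted pairs are conjugate under $\mathbf H^0(\mathbb C)$ [Vu]. So $\sigma$ acts canonically on $\Lambda$ and commutes with $\gamma$. The weight lattice $\Xi_X=X^*(\mathbf T/\mathbf T\cap\mathbf H)$ is also canonical and $\gamma$-stable.

Let $\Phi\supset\Delta$ be the roots and simple roots, and $\Phi_L\supset\Delta_L$ those fixed by $\sigma$. Let $Q$ be the root lattice. A superscript $-$ denotes the part on which $\sigma=-1$.

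Let $I$ index the simple restricted roots. For $i\in I$, add to $\Delta_L$ the simple roots restricting to $i$, and discard the components contained in $\Delta_L$. Call the result $\Delta_i$. It is a Satake diagram of rank one, so $\sigma$ acts on its span as the reflection in a vector $\beta_i$. There are two types.

* **Type R.** $\Delta_i$ has type $A_n$, $B_n$, $C_n$ or $F_4$, and $\beta_i$ is the root whose coroot is highest. Put $R_i=\{\beta_i\}$.
* **Type D.** $\Delta_i$ has type $D_n$ with $n\ge2$, and $\beta_i=2\varepsilon_1$. Put $R_i=\{\varepsilon_1-\varepsilon_n,\ \varepsilon_1+\varepsilon_n\}$.

The $\beta_i$ are primitive in $Q$. They form the set $\Sigma$ of normalized spherical roots.

Put $s_i=\prod_{\alpha\in R_i}s_\alpha$. It commutes with $\sigma$, preserves $\Delta_L$, and acts on $\Lambda^-$ as the reflection in $\beta_i$. The set $N(s_i)$ consists of the roots whose restriction is a positive multiple of $\beta_i$.

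An element of $W$ that is trivial on $\Lambda^-$ lies in $W_L$. So the group $W_X=\langle s_i\rangle$ maps isomorphically to the restricted Weyl group. The description of $N(s_i)$ shows that lengths in $W$ add along reduced words in $W_X$. The longest element of $W_X$ is $w_X=w_Lw_0$, and $N(w_X)=\Phi^+\setminus\Phi_L$.

**Lemma 1.** $Q^-=\mathbb Z\Sigma$.

*Proof.* The two types show that $(1-\sigma)Q\subset\mathbb Z\Sigma$. Let $Q_o$ be spanned by the roots with $\sigma\alpha=-\alpha$. Such a root is $W_X$-conjugate to a multiple of some $\beta_i$, so $Q_o\subset\mathbb Z\Sigma$.

These roots are exactly those vanishing on a generic $\sigma$-fixed coweight $x$. Choose a basis of $\Phi$ making $x$ dominant. Then $Q/Q_o$ is free on the simple roots not vanishing on $x$. The involution $\sigma$ preserves the monoid they generate, so it permutes this basis. Hence anti-invariant elements of $Q/Q_o$ lie in the image of $1-\sigma$, and $Q^-=Q_o+(1-\sigma)Q$. ∎

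Put $\Xi=\Xi_X+\mathbb Z\Sigma$. The coroots $\alpha^\vee$ with $\alpha\in R_i$ have a common restriction $\beta_i^\vee$ to $\Xi$. Let $\hat G_X$ be the reductive group with maximal torus $\hat A=\Xi\otimes\mathbb C^\times$, simple coroots $\beta_i$ and simple roots $\beta_i^\vee$.

### 3.2. The maps $\iota$ and $\eta$

Let $\eta$ be the principal $SL_2$ of $\hat L$, with nilpotent element $e_L=\sum_{\alpha\in\Delta_L}e_\alpha$ and neutral element $2\rho_L$. It commutes with $\gamma$ and with $n(W_X)$.

Write $s_i=v\,w_J\,v^{-1}$ with lengths adding, where $J\subset\Delta_i$, $vJ=R_i$ and $w_J=\prod_{\alpha\in J}s_\alpha$.

* In type R, use a palindromic reduced expression of the reflection $s_i$. Then $J=\{\alpha\}$, and we put $E_i=\mathrm{Ad}\,n(v)\,e_\alpha$.
* In type D, take $J=\{\alpha',\alpha''\}=\{\varepsilon_{n-1}\mp\varepsilon_n\}$ and $v=s_{\varepsilon_1-\varepsilon_2}\cdots s_{\varepsilon_{n-2}-\varepsilon_{n-1}}$. Put $E_i=\mathrm{Ad}\,n(v)(e_{\alpha'}-e_{\alpha''})$.

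Define $F_i$ in the same way from the $f_\alpha$. Then $(E_i,\beta_i,F_i)$ is an $\mathfrak{sl}_2$-triple.

**Lemma 2.** These triples and the natural map $\hat A\to\hat T$ define a homomorphism $\iota:\hat G_X\to\hat G$ with finite kernel. Its image commutes with $\eta$. There is a unique action of $\Gamma$ on $\hat G_X$ making $\iota$ equivariant.

*Proof.* Let $i\ne k$. The weights occurring in $[E_i,F_k]$ have coefficients of both signs on the simple roots, so $[E_i,F_k]=0$. Also $[x,E_i]=\langle x,\beta_i^\vee\rangle E_i$ for $x\in\Xi$, and similarly for $F_i$. The Serre relations follow from $\mathfrak{sl}_2$-theory. The resulting map of Lie algebras is injective on the Cartan subalgebra, hence injective. It integrates because it does so on $\hat A$.

In type R, $E_i$ is a highest root vector of the dual of $\Delta_i$, and its root is orthogonal to $\Delta_L$. So it commutes with $\hat L_{\rm der}$. The same conclusion is clear in type $D_2$.

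In type $D_n$ with $n\ge3$, the diagram symmetry gives $E_i=[y,e_{\alpha'}-e_{\alpha''}]$, where $y$ is a root vector for $\varepsilon_1-\varepsilon_{n-1}$. Then
$$[e_{\alpha'}+e_{\alpha''},E_i]=-\big((\mathrm{ad}\,e_{\alpha'})^2-(\mathrm{ad}\,e_{\alpha''})^2\big)y=0 .$$
The other summands of $e_L$, and $2\rho_L$, commute with $E_i$ for weight reasons. So $E_i$ commutes with $\eta$. So does $F_i$, by symmetry, and so does the image of $\hat A$, which lies in $Z(\hat L)$.

These descriptions show that $\gamma$ permutes the lines $\mathbb CE_i$ and the lines $\mathbb CF_i$. It preserves $\Xi$, so it lifts uniquely to $\hat G_X$. ∎

Put ${}^LG_X=\hat G_X\rtimes\Gamma$ and $\bar A=\iota(\hat A)$. The action need not preserve a pinning. For instance $\gamma E_i=-E_i$ if $\gamma$ flips a diagram $\Delta_i$ of type $A_{2k}$. This accounts for the $E$-group in case 3 of [MR].

### 3.3. The twisted group

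Choose a cocycle $b$ in $\mathrm{Hom}(\pi_1(\mathbf H^0),\mathbb C^\times)$ with $\chi_b=\chi|_{\mathbf H^0(\mathbb R)}$. It is trivial on $\mathbb C^\times$, since $d\chi=0$.

The torus $\mathbf T_H=(\mathbf T^\sigma)^0$ has dual torus $\hat T/\bar A$. The map $X_*(\mathbf T_H)\to\pi_1(\mathbf H^0)$ is independent of the adapted pair, hence $\gamma$-equivariant. It sends $b$ to a map $\bar b:W_{\mathbb R}\to\hat T/\bar A$. Let $t_\chi\in\hat T$ lift $\bar b(j)$. Then $t_\chi\gamma(t_\chi)\in\bar A$.

The coroots of $\mathbf L$ vanish in $\pi_1(\mathbf H^0)$, so $t_\chi\in Z(\hat L)$.

Suppose $R_i=\{\alpha,-\sigma\alpha\}$ is of type D. The root homomorphism $r:SL_2\to\mathbf G$ of $\alpha$ commutes with $\sigma r$, so $g\mapsto r(g)\sigma(r(g))$ maps $SL_2$ to $\mathbf H^0$. Thus $\alpha^\vee+\sigma\alpha^\vee$ vanishes in $\pi_1(\mathbf H^0)$, and $t_\chi$ preserves $\mathbb CE_i$ and $\mathbb CF_i$. In type R it does so trivially.

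Hence $t_\chi$ normalizes $\iota(\hat G_X)$, and
$${}^LG_{X,\chi}=\iota(\hat G_X)\ \sqcup\ \iota(\hat G_X)\,t_\chi\gamma$$
is a subgroup of ${}^LG$ commuting with $\eta$.

## 4. Tits lifts and $\hat G_X$

For $w\in W_X$, the involution $-\sigma$ acts on $N(w)$. Choose one root in each orbit with two elements, and let $\zeta(w)$ be the sum of the chosen roots. Changing one choice changes $[\zeta(w)]$ by $[\alpha+\sigma\alpha]=[\alpha-\sigma\alpha]\in\bar A$.

**Lemma 3.** There is a representative $m_w\in\hat G_X$ of $w$ with $n(w)=[\zeta(w)]\,\iota(m_w)$.

*Proof.* By the preceding remark, the statement does not depend on the choices. First let $w=s_i=vw_Jv^{-1}$. By §2.2,
$$n(s_i)=n(v)n(w_J)n(v)^{-1}\Big[\sum_{\alpha\in N(v)}\alpha\Big],\qquad N(s_i)=N(v)\sqcup R_i\sqcup(-s_iN(v)).$$
On $N(v)$ we have $s_i=\sigma$. This is clear in type R. In type D it holds because $N(v)=\{\varepsilon_1-\varepsilon_k:1<k<n\}$.

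Let $m_i$ be the representative of $s_i$ with $\iota(m_i)=\exp(E_i)\exp(-F_i)\exp(E_i)$.

In type R, $\iota(m_i)=n(v)n(w_J)n(v)^{-1}$, and $-\sigma$ fixes $\beta_i$.

In type D, $\iota(m_i)=n(v)n(s_{\alpha'})n(s_{\alpha''})^{-1}n(v)^{-1}$. Hence $n(v)n(w_J)n(v)^{-1}=\iota(m_i)[v\alpha'']$, and $v\alpha''$ is one of the two roots in the orbit $R_i$.

In both cases $n(s_i)=\iota(m_i)[\zeta(s_i)]=[-s_i\zeta(s_i)]\,\iota(m_i)$. Since $-s_i$ permutes $N(s_i)$ and commutes with $\sigma$, the sum $-s_i\zeta(s_i)$ is another choice of $\zeta(s_i)$.

The general case follows by induction on length. If lengths add, then $n(ws_i)=n(w)n(s_i)$ and $N(ws_i)=N(w)\sqcup wN(s_i)$. So $\zeta(w)+w\zeta(s_i)$ is a choice of $\zeta(ws_i)$. ∎

## 5. The base parameter

Assume that $\mathfrak s_0$ has a Cartan subspace $\mathfrak a_0$ with $\mathfrak a_0'=\mathfrak a_0\cap\mathfrak g'\subset\mathfrak k_0$. Take $\mathbf A$ with Lie algebra $\mathfrak a$. Any positive system of restricted roots gives a $\theta$-stable $\mathfrak q=\mathfrak l\oplus\mathfrak u$ with $\sigma\mathfrak u=\bar{\mathfrak u}$.

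Let $\mathbf T$ be a $\theta$-stable maximally split maximal torus of $\mathbf L$. Choose a Borel subgroup containing $\mathbf T$ with Lie algebra in $\mathfrak q$. This pair is adapted.

Complex conjugation acts on $X^*(\mathbf T)=\Lambda$ by $-\theta$, and it exchanges $\mathfrak u$ and $\bar{\mathfrak u}$. So $-\theta\in W_L\kappa$, where $\kappa=w_X\gamma$. In particular $-\theta$ and $\kappa$ agree on $Z(\hat L)$ and on $\Lambda^-$.

Let $\delta(k)=\det(\mathrm{Ad}\,k\,|\,\mathfrak u\cap\mathfrak p)$ for $k\in L\cap K$. Regard $d$, the trace of $\mathfrak a$ on $\mathfrak u\cap\mathfrak p$, as an element of $\frac12Q^-$.

**Proposition 4.** There is a parameter $\phi_0:W_{\mathbb R}\to{}^LG_X$ with
$$\phi_0(z)=(z/\bar z)^{\rho_u-d},\qquad\phi_0(j)=m\gamma,$$
where $m$ represents $w_X$. It satisfies $\iota\phi_0=a_0\xi$, where $a_0$ is a bounded cocycle in $Z(\hat L)$ with $d\chi_{a_0}=-d$ and $\chi_{a_0}|_{L\cap K}=\delta^{-1}$.

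*Proof.* We may assume that $\mathbf G$ is adjoint. Indeed, the inclusions $Q\subset\Lambda$ and $\mathbb Z\Sigma\subset\Xi$ give maps of dual groups compatible with $\iota$, $\gamma$ and $\xi$, and $\delta$ is pulled back from the adjoint group.

In the adjoint case, Lemma 1 gives $\Xi=\Lambda^-$, so $\iota$ is injective. Also $\kappa=-1$ on $\Xi$.

Put $\zeta=\zeta(w_X)$. By Lemma 3, choose $m$ with $\iota(m)=[\zeta]\,n(w_X)$. Both $\iota(m)$ and $n(w_X)$ commute with $e_L$, so $[\zeta]\in Z(\hat L)$.

*Step 1: $\phi_0$ is a homomorphism.* The element $m\gamma$ inverts $\hat A$, so it remains to check that $(m\gamma)^2=\phi_0(-1)$. Since $\xi(j)^2=[2\rho_u]$, we have
$$\iota(m\gamma)^2=[\zeta-\theta\zeta+2\rho_u].$$
We must therefore show that $\zeta-\theta\zeta\equiv2d\pmod{2Q}$.

Consider the orbit of a root $\alpha$ of $\mathfrak u$ under the group generated by $\theta$ and $-\sigma$. It contributes $r(\alpha-\sigma\alpha)$ to $2d$, where $r$ is the dimension of the $\mathfrak p$-part of the sum of its root spaces. In an orbit of four elements, use $\alpha$ and $\theta\alpha$ to define $\zeta$. The possibilities are:

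| Orbit | Contribution to $\zeta-\theta\zeta$ | Contribution to $2d$ |
|---|---|---|
| $\sigma\alpha=-\alpha$ | $0$ | $2r\alpha$ |
| four elements | $0$ | $2(\alpha-\sigma\alpha)$ |
| $\theta\alpha=\alpha\ne-\sigma\alpha$ | $0$ | $0$ or $2(\alpha-\sigma\alpha)$ |
| $\theta\alpha=-\sigma\alpha\ne\alpha$ | $\pm(\alpha+\sigma\alpha)$ | $\alpha-\sigma\alpha$ |

In the third row, $\theta$ has the same sign on $\mathfrak g_\alpha$ and $\mathfrak g_{-\sigma\alpha}$, because it commutes with $\sigma$ and preserves the Killing form. In every row the two contributions agree modulo $2Q$.

Thus $\iota\phi_0=a_0\xi$, where $a_0$ is the cocycle in $Z(\hat L)$ with $a_0(z)=(z/\bar z)^{-d}$ and $a_0(j)=[\zeta]$.

*Step 2: the identity component of $L\cap K$.* We have $\mathfrak l\cap\mathfrak k=\mathfrak a\oplus(\mathfrak l\cap\mathfrak k\cap\mathfrak h)$. On $\mathfrak a$, both $\chi_{a_0}$ and $\delta^{-1}$ have differential $-d$. On the second summand $d\chi_{a_0}$ vanishes. So does the differential of $\delta$, because $\sigma$ and the Killing form make $\mathfrak u\cap\mathfrak p$ a self-dual module for that summand.

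*Step 3: the other components.* By §2.1 it suffices to consider $x(-1)$, where $x\in X_*(\mathbf T)$ and $\theta x=-x$. Since $\mathfrak a\subset\mathfrak k$, we have $\sigma x=x$ and $\langle d,x\rangle=0$.

The character $\chi_{a_0}\circ x$ of $\mathbb R^\times$ has parameter $x\circ a_0$. This parameter is trivial on $\mathbb C^\times$ and sends $j$ to $(-1)^{\langle\zeta,x\rangle}$. So $\chi_{a_0}(x(-1))=(-1)^{\langle\zeta,x\rangle}$.

Let $\mathfrak u_k$ be the subspace of $\mathfrak u$ of $x$-weight $k$. The involution $-\sigma$ exchanges the roots of $\mathfrak u_k$ and $\mathfrak u_{-k}$. Hence
$$\langle\zeta,x\rangle\equiv\sum_{k>0}k\dim\mathfrak u_k\pmod 2 .$$
The involution $\theta$ also exchanges $\mathfrak u_k$ and $\mathfrak u_{-k}$. So for $k>0$ the $\mathfrak p$-part of $\mathfrak u_k\oplus\mathfrak u_{-k}$ has dimension $\dim\mathfrak u_k$, and $x(-1)$ acts on it by $(-1)^k$. Therefore $\delta(x(-1))=(-1)^{\langle\zeta,x\rangle}$. ∎

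## 6. Discrete series for disconnected groups

Let $C^\infty(G/H,\chi)$ consist of the smooth functions with $f(gh)=\chi(h)^{-1}f(g)$. Call an irreducible unitary representation of $G$ *$\chi$-discrete* if its Harish-Chandra module embeds in this space, with functions that are square integrable on $G'/H'$.

Irreducible subrepresentations of $L^2(G/H,\chi)$ are $\chi$-discrete. This follows from Fubini's theorem, since $|f|$ is invariant under the centre. The same argument shows that they exist only if the centre of $\mathfrak g$ meets $\mathfrak p\cap\mathfrak s$ trivially. It also shows that the representations $\tau\otimes e^\nu$ in (Pl) are $\chi$-discrete for $M$.

The next proposition extends the description in [MR, §2] to all reductive groups. It uses no multiplicity one theorem.

**Proposition 5.** Let $\pi$ be $\chi$-discrete. Then the assumption of §5 holds. For some $\mathfrak q$ as in §5, $\pi$ embeds in $A_{\mathfrak q}(\pi_L)$, where $\pi_L$ is a fair unitary character such that
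$$\pi_L\,\chi_{a_0}^{-1}=\chi\quad\text{on }L\cap H .$$

*Proof.* Restriction to $G'$ gives a nonzero map $\pi\to\mathcal D$, so the assumption of §5 holds. Choose $\lambda$ such that the projection $\pi\to V_\lambda$ is nonzero, and let $\mathfrak q$ be defined by $\lambda$.

Put $C=L\cap H\cap K$. It acts on functions on $G'/H'$ by $(cf)(g)=f(c^{-1}gc)$. Conjugation by $C$ preserves all the data in (D2). So $C$ preserves every summand of $\mathcal D$, and it acts by the same formula in the model (D2).

Put $G^\flat=G_eC$ and $K^\flat=K_eC$. The centralizer of a torus in $K_e$ is connected, so $L^\flat:=L\cap G^\flat=L_eC$. For $f\in\pi$ we have $f(c^{-1}g)=\chi(c)f(c^{-1}gc)$. Hence the projection is a surjection of $(\mathfrak g,K^\flat)$-modules
$$\pi\to V_\lambda\otimes\chi .$$
Here $\otimes\chi$ twists the action of $C$, and the connected centre acts as it does on $\pi$.

*Step 1: moving away from the walls.* For a large integer $n$, let $\mu=4n\rho_u$. This is the character $\det(\mathfrak u)^{2n}$ of $\mathbf L$. It is trivial on $\mathbf L\cap\mathbf H$, because $\sigma\mathfrak u=\bar{\mathfrak u}$.

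Let $F$ be the algebraic representation with highest weight $\mu$, and $v^*$ a lowest weight vector of $F^*$. For $v\in F$, the function $f_v(g)=\langle v,gv^*\rangle$ on $G^d$ satisfies
$$f_v(gman)=a^{-\mu}f_v(g),\qquad f_v(c^{-1}gc)=f_{cv}(g).$$
These functions have no common zero, and multiplying by them does not enlarge supports. So multiplication in the model (D2) gives a nonzero equivariant map $V_\lambda\otimes F\to V_{\lambda+\mu}$. By (D1) it is onto. We obtain a surjection of $(\mathfrak g,K^\flat)$-modules
$$\pi\otimes F\to V':=V_{\lambda+\mu}\otimes\chi .$$

*Step 2: identifying $V'$.* Cohomological induction commutes with induction from open subgroups. By (D1), Frobenius reciprocity and §2.1, $V'$ is therefore the module $A_{\mathfrak q}(\pi^\flat)$ of $G^\flat$, for some character $\pi^\flat$ of $L^\flat$.

The $(\mathfrak u\cap\mathfrak k)$-invariants in its lowest $K^\flat$-type form a line, on which $C$ acts by $\pi^\flat\delta$ [KV, §V.6]. Evaluation at the origin is $(\mathfrak k\cap\mathfrak h)$-invariant and transforms by $\chi$ under $C$. It is nonzero on that line, by (D3) and the equality $\mathfrak k=(\mathfrak k\cap\mathfrak h)+(\mathfrak k\cap\mathfrak q)$. Hence $\pi^\flat\delta=\chi$ on $C$.

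Frobenius reciprocity now gives a character $\pi'$ of $L$ extending $\pi^\flat$, and a nonzero map of $(\mathfrak g,K)$-modules
$$\pi\to A_{\mathfrak q}(\pi')\otimes F^* .$$

*Step 3: moving back.* This is the usual translation argument in the fair range (compare [Vo]). Filter $F^*$ by $\mathfrak q$-submodules whose quotients $F_\nu$ are irreducible $\mathbf L$-modules of highest weight $\nu$. By the tensor identity and the long exact sequences, $A_{\mathfrak q}(\pi')\otimes F^*$ is built from the modules cohomologically induced from the $\pi'\otimes F_\nu$. These have $\mathfrak g'$-infinitesimal character $\lambda+\rho_L+(\mu+\nu)$.

The weight $\mu+\nu$ is a sum of positive roots and is dominant for $\mathbf L$. So it has nonnegative inner product with both $\lambda$ and $\rho_L$. Thus
$$|\lambda+\rho_L+\mu+\nu|>|\lambda+\rho_L|\quad\text{unless }\nu=-\mu .$$
The infinitesimal character of $\pi$ is $\lambda+\rho_L$. So $\pi$ embeds in $A_{\mathfrak q}(\pi_L)$, where $\pi_L=\pi'\mu^{-1}$.

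The differential of $\pi_L$ is $\lambda-\rho_u$ on $\mathfrak l\cap\mathfrak g'$. On the centre it is that of the central character of $\pi$. So $\pi_L$ is unitary, fair, and trivial on $(L\cap H)_e$. Finally $\pi_L\delta=\chi$ on $C$, and $L\cap H=C\,(L\cap H)_e$. Proposition 4 gives the stated equality. ∎

## 7. Proof of Theorems A and B

Write $\mathcal G$ for ${}^LG_X$ in Theorem A, where $\chi=1$. Write $\mathcal G$ for ${}^LG_{X,\chi}$ in Theorem B.

**Proposition 6.** Let $\pi\subset A_{\mathfrak q}(\pi_L)$ be as in Proposition 5. There is a bounded parameter $\phi:W_{\mathbb R}\to\mathcal G$ whose image in ${}^LG$ is $a\xi$, where $a$ is a cocycle in $Z(\hat L)$ with $\chi_a=\pi_L$. The centralizer of $\phi$ in $\mathcal G^0$ is the group of $\kappa$-fixed points of the maximal torus.

*Proof.* Put $\omega=\pi_L\chi_{a_0}^{-1}$. This is a unitary character of $L$, equal to $\chi$ on $L\cap H$.

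*Untwisted case.* The character $\omega|_T$ factors through $T/(T\cap H)$, an open subgroup of $(\mathbf T/\mathbf T\cap\mathbf H)(\mathbb R)$. Extend it to a unitary character of the latter group. Its parameter is a cocycle in $\Xi_X\otimes\mathbb C^\times$ for the action $\kappa$.

Let $c$ be the image of this cocycle in $\hat A$. Since $\phi_0(j)$ acts on $\hat A$ by $\kappa$, the product $\phi=c\,\phi_0$ is a homomorphism. Its image in ${}^LG$ is $a\xi$, with $a=\iota(c)a_0$.

*Twisted case.* Let $c:W_{\mathbb R}\to\hat T$ be a cocycle attached to $\omega|_T$. Since $\omega=\chi$ on $\mathbf T_H(\mathbb R)$, the image of $c$ in $\hat T/\bar A$ is cohomologous to $\bar b$. Changing $c$ by a coboundary, we may assume that this image equals $\bar b$.

Then $c(\mathbb C^\times)\subset\bar A$ and $c(j)\in t_\chi\bar A$, so $c$ is a cocycle in $Z(\hat L)$. The homomorphism $\phi=c\cdot\iota\phi_0$ takes values in ${}^LG_{X,\chi}$. It equals $a\xi$, with $a=ca_0$.

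In both cases $\chi_a=\omega\chi_{a_0}=\pi_L$ on $T$, and hence on $L$ by §2.1.

We have $\phi(z)=z^{\tilde\lambda}\bar z^{\kappa\tilde\lambda}$, where $\tilde\lambda=d\pi_L+\rho_u$ is the sum of $\lambda$ and a central term. The roots of $\hat G_X$ are restrictions of coroots $\alpha^\vee$ with $\alpha\notin\Phi_L$, and none of these vanishes on $\tilde\lambda$. So the centralizer of $\phi(\mathbb C^\times)$ is the maximal torus, on which $\phi(j)$ acts by $\kappa$. ∎

**Proof of assertion (1).** Let $\pi\subset L^2(G/H,\chi)$ be irreducible. By §6, $\pi$ is $\chi$-discrete and $\mathfrak a\subset\mathfrak k$. So $\kappa=-1$ on $\Xi$. The parameter $\phi$ of Proposition 6 then has finite centralizer and is trivial on $\mathbb R_{>0}$. By (P) with $M=G$, we get $\pi\in\Pi(\psi_\phi)$. ∎

**Proof of assertion (2).** Take a summand $\int^\oplus\mathrm{Ind}_P^G(\tau\otimes e^\nu)\,d\nu$ from §2.5. We first compare the $L$-groups attached to $(\mathbf M,\mathbf M\cap\mathbf H)$ and $(\mathbf G,\mathbf H)$.

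The group $\mathbf M$ is the centralizer of a torus inverted by $\sigma$, and $\sigma\mathbf P$ is opposite to $\mathbf P$. So if $(\mathbf T,\mathbf B_M)$ is adapted for $\mathbf M$, then $(\mathbf T,\mathbf B_M\mathbf N)$ is adapted for $\mathbf G$. Since $\mathbf P$ is real, ${}^LM=\hat M\rtimes\Gamma$ is a standard Levi subgroup of ${}^LG$.

The two spaces have the same $\Delta_L$, $\eta$ and $\Xi_X$. The triples $(E_i,\beta_i,F_i)$ for $\mathbf M$ form a subset of those for $\mathbf G$. Hence the $L$-group of $\mathbf M/\mathbf M\cap\mathbf H$ maps by an isogeny onto a standard Levi subgroup of ${}^LG_X$, compatibly with $\iota$.

In the twisted case, use for $\mathbf M$ the image of $b$ under the map dual to $(\mathbf M\cap\mathbf H)^0\subset\mathbf H^0$. This gives the same $t_\chi$. So the twisted group for $\mathbf M$ is a Levi subgroup of ${}^LG_{X,\chi}$.

Apply Propositions 5 and 6 to the representation $\tau\otimes1$ of $M$. This gives $\mathfrak q$, $a$ and $\phi$. Since $\kappa=-1$ on the spherical roots for $\mathbf M$, the centralizer of $\phi$ in the Levi subgroup is finite modulo its centre. So $\phi$ is discrete there.

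Each $\nu\in i(\mathfrak a_{M,0}\cap\mathfrak s)^*$ lies in $\Xi\otimes\mathbb C$, is fixed by $\gamma$, and is central in $\hat{\mathfrak m}$. So $\phi_\nu(w)=|w|^\nu\phi(w)$ is a bounded parameter in $\mathcal G$. Its image in ${}^LM$ is $a_\nu\xi$, where $\chi_{a_\nu}=\chi_ae^\nu$. Moreover
$$\tau\otimes e^\nu\subset A_{\mathfrak q}(\chi_{a_\nu}).$$

Since $M$ is the centralizer of $\mathfrak a_M\cap\mathfrak s$, the centralizer of $\psi_{\phi_\nu}(\mathbb R_{>0})$ is $\hat M$ for $\nu$ outside finitely many hyperplanes. For these $\nu$, (P) shows that every constituent of $\mathrm{Ind}_P^G(\tau\otimes e^\nu)$ lies in $\Pi(\psi_{\phi_\nu})$. ∎

## 8. Proof of Theorem C

By hypothesis $\Xi=\Xi_X$, and §5 applies with $\kappa=-1$ on $\Xi$. Fix $\mathfrak q$ as in §5.

Let $\phi$ have finite centralizer. Then $\phi(j)$ acts with finitely many fixed points on the connected reductive centralizer of $\phi(\mathbb C^\times)$. That centralizer is therefore a torus, and $\phi(j)$ inverts it.

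After conjugation, $\phi(z)=(z/\bar z)^\lambda$ with $\lambda$ dominant and regular, and $\phi(j)\in\hat A\phi_0(j)$. All elements of this coset are $\hat A$-conjugate and have the same square. So $\lambda$ determines the class of $\phi$, and
$$\mu:=\lambda-\rho_u+d\in\Xi_X .$$

Let $\lambda$ be far from the walls. Then $\mu$ is a dominant character of $L$, trivial on $L\cap H$. By the Cartan–Helgason theorem and (D3), $V_\lambda\neq0$.

Evaluation at the origin is, up to a scalar, the only $(K'\cap H')$-invariant functional on the lowest $K'$-type, and it is nonzero on the highest weight line. The group $A\cap H$ normalizes $K'\cap H'$ and acts trivially on that line. So it fixes this functional.

The decomposition $K'=(K'\cap H')A(K'\cap H')$ gives $G'\cap H=(A\cap H)H'$. Take $f$ in the lowest $K'$-type with $f(1)\ne0$, and average it on the right over the finite group $(G'\cap H)/H'$. The average is nonzero at the origin. Extended by zero, it is a nonzero $K$-finite function in $L^2(G/H)$, on which the invariant differential operators act by the character attached to $\lambda$.

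This function generates a finite sum of discrete series representations. Let $\pi$ be one of them. The element of $i\mathfrak a_0^*$ chosen for $\pi$ in Proposition 5 is conjugate to $\lambda$ under the restricted Weyl group. So it gives the same dominant element of $\Xi\otimes\mathbb R$. The parameter attached to $\pi$ in §7 is therefore conjugate to $\phi$. ∎
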